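\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\newtheorem{TheoremX}{Theorem}
\renewcommand{\theTheoremX}{\Alph{TheoremX}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\CA}{\mathcal A}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\id}{\mathit{id}}

\begin{document}

\title[Non-elliptic periodic points]{Non-elliptic Periodic Points and the Spectral Norm of Iterates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a Hamiltonian diffeomorphism of $\CP^n$ has infinitely many periodic points once it has a periodic point with one Floquet multiplier off the unit circle, provided that the unit multipliers avoid a finite list of resonances depending only on $n$. No twist or non-degeneracy condition is imposed. This follows from a polynomial lower bound for the spectral norm of the iterates. The main tool is a crossing energy theorem in which pseudo-orbits are measured by the sum of their errors, and which therefore applies to orbits with neutral directions.
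\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}
This paper concerns the following question about Hamiltonian diffeomorphisms of $\CP^n$.
\begin{quote}
\emph{If there are only finitely many periodic points, must all of them be elliptic?}
\end{quote}
A periodic point is called elliptic when all its Floquet multipliers lie on the unit circle. The answer is yes for linear rotations, and it is expected to be yes in general.

Two methods have been applied to the question. The first is dynamical. Ginzburg and G\"urel proved that a single hyperbolic periodic point forces infinitely many periodic points, \cite{GG:hyp}; see also \cite{Al}. Their argument rests on a lower bound, independent of the period, for the energy of Floer cylinders asymptotic to the iterates of the point. Such a crossing energy bound holds for every locally maximal periodic orbit, \cite{GG:PR}. A point with unit multipliers, however, need not be locally maximal.

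The second method compares iterated indices with those of a linear rotation. It identifies the multipliers in low dimensions or under non-resonance conditions on that rotation; see \cite{GG:RvsPR}. For dynamically convex Reeb flows with finitely many closed orbits, it yields two elliptic orbits in every dimension and, in the non-degenerate case, the ellipticity of all orbits on $S^5$; see \cite{CGG:HZ} and references therein. This method has an intrinsic limitation. A quadruple of multipliers off the unit circle has the same iterated indices as a pair of rotations by opposite irrational angles, and such pairs do occur for linear rotations.

Here we answer the question affirmatively in all dimensions, except at points whose unit multipliers satisfy one of finitely many resonance relations. At those points we obtain only a restriction on the normal form, and the question in full generality remains open.

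The proof plays two rates against each other. When $\varphi$ has finitely many periodic points, the spectral norm $\gamma(\varphi^k)$ decays polynomially along a subsequence; this goes back to \cite{GG:PR}. We show that a non-elliptic point without resonances of low order permits only slower decay. Lower bounds on $\gamma(\varphi^k)$ have previously been derived from hyperbolic periodic points in \cite{CGG:spec}, and from invariant annuli, sublevel sets and Lagrangian tori in \cite{AS}.

The new technical ingredient is Theorem \ref{thm:CE}. As in \cite{CGG:ent,CGGM}, we treat loops on a Floer cylinder of small energy $E$ as pseudo-orbits. There the loops are the circles $\{s=\mathit{const}\}$, and each individual error is small. We use slanted loops and a length--area argument to make the \emph{sum} of the errors of order $\sqrt{E\log k}$, where $k$ is the period. This is enough to control neutral directions.

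\subsection{Main definitions and results}
All maps are $C^\infty$. Let $x$ be a periodic point of a symplectomorphism, and let $\Lambda$ be its linearized return map. List the unit eigenvalues of $\Lambda$, with multiplicity, as $e^{\pm2\pi i\theta_1},\dots,e^{\pm 2\pi i\theta_m}$, where $m\geq 0$. A \emph{resonance} of $x$ is a vector $a\in\Z^m\setminus\{0\}$ with $\langle a,\theta\rangle\in\Z$. Its \emph{order} is $|a|=\sum|a_j|$.

\begin{TheoremX}\label{thm:A}
Assume that $\varphi\in\Ham(\CP^n)$ has a non-elliptic periodic point with no resonances of order less than or equal to $(2n+2)^{n/2+2}$. Then $\varphi$ has infinitely many periodic points.
\end{TheoremX}

For $m=0$ this is the theorem of \cite{GG:hyp} for $\CP^n$. In general the hypothesis involves only $\Lambda$, and it holds on an open and dense subset of the non-elliptic symplectic matrices. It allows arbitrary resonances of high order, including roots of unity. When the multipliers off the unit circle are real, it suffices to exclude resonances of order at most $4n+4$.

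In contrast with the Birkhoff--Lewis theorem, \cite{Mo}, there is no twist condition. The result is global: the germ at the point may be linear and have no other periodic points.

To state the underlying estimate, we recall the Birkhoff normal form; see, e.g., \cite{MO}. Let $x$ be a fixed point of $\varphi$, let $\Lambda_s$ be the semisimple part of $\Lambda$, and let $K\geq3$. There are Darboux coordinates $w$ centered at $x$ in which
\begin{equation}\label{eq:NF}
\varphi(w)=\Lambda\circ\varphi_G(w)+O\big(|w|^K\big),\qquad G\circ\Lambda_s=G.
\end{equation}
Here $G$ is a polynomial with terms of degrees $3,\dots,K$, and $\varphi_G$ is the time-one map of its local flow. Denote by $E^c$, $E^s$ and $E^u$ the center, stable and unstable subspaces of $\Lambda$.

\begin{Definition}\label{def:int}
The point $x$ is \emph{$K$-integrable} if $\Lambda|_{E^c}$ is semisimple and, for some normal form \eqref{eq:NF}, there are commuting quadratic Hamiltonians $\mu=(\mu_1,\dots,\mu_r)$, $r\geq0$, such that
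\begin{itemize}
\item their flows generate a relatively compact group, commute with $\Lambda$ and preserve $G$;
\item $G=N\circ\mu$ on $E^c$, where $N$ is a polynomial without constant and linear terms.
\end{itemize}
\end{Definition}

For example, $x$ is $K$-integrable when $\Lambda|_{E^c}$ is semisimple and $G|_{E^c}=0$, regardless of resonances. It is also $K$-integrable when it has no resonances of low order; see Lemma \ref{lem:int}.

\begin{TheoremX}\label{thm:B}
Let $M$ be a closed, simply connected, monotone symplectic manifold. Assume that $\varphi\in\Ham(M)$ has a non-elliptic $K$-integrable fixed point. Then, for some $c>0$ and all $k\geq2$,
\[
\gamma\big(\varphi^k\big)\geq \frac{c}{k^{2/(K-1)}\,(\log k)^2}.
\]
\end{TheoremX}

The same lower bound then holds for the Hofer norm.

\begin{Remark}[The remaining case]
The proof of Theorem \ref{thm:A} shows that if $\varphi\in\Ham(\CP^n)$ has finitely many periodic points, then every $(2n+2)$-integrable periodic point is elliptic. The method does not cover Jordan blocks in $E^c$ or general resonant terms of low degree. These can carry pseudo-orbits away from $x$ well before the recurrence time.
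\end{Remark}

Section \ref{sec:prelim} collects the facts we need about barcodes, normal forms and recurrence. In Section \ref{sec:CE} we state the crossing energy theorem and deduce Theorems \ref{thm:B} and \ref{thm:A} from it. Its proof is given in Section \ref{sec:pfCE}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Barcodes and the spectral norm}
Throughout, $(M^{2n},\omega)$ is closed, simply connected and monotone, and $\lambda_0>0$ generates $\langle\omega,\pi_2(M)\rangle$. Floer homology is taken over $\Q$.

A Hamiltonian $F$ is defined on a time interval $[0,L]$ and vanishes near its ends, so it can be viewed as $L$-periodic. Its time-$L$ map is $\varphi_F$. We write $F*G$ for the concatenation ``first $F$, then $G$'', which generates $\varphi_G\varphi_F$. The Hamiltonian $\bar F$ generates the reversed path, with time-$L$ map $\varphi_F^{-1}$.

The action $\CA_F$ of a capped loop is the integral of $F$ along the loop minus the symplectic area of the capping. Floer cylinders are solutions $u\colon\R\times\R/L\Z\to M$ of
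\[
\partial_su+J_t\big(\partial_tu-X_F(u)\big)=0
\]
with finite energy $E(u)=\iint|\partial_su|_t^2\,ds\,dt$, where $|\cdot|_t$ is the norm given by $\omega$ and $J_t$; see \cite{Sa}. A cylinder is \emph{trivial} when $E(u)=0$.

The filtered Floer homology of a non-degenerate Hamiltonian is described by a $\Z$-graded barcode; see, e.g., \cite{KS,UZ}. The finite endpoints of the bars of degree $i$ are actions of capped orbits of Conley--Zehnder index $i$ or $i+1$. By a \emph{perturbation} of $F$ we mean a sufficiently $C^\infty$-small non-degenerate perturbation.

Set $\gamma(H)=c([M],H)+c([M],\bar H)$, where $c$ is the spectral invariant, and let $\gamma(\varphi)$ be the infimum of $\gamma(H)$ over all $H$ generating $\varphi$. This is a conjugation-invariant norm on $\Ham(M)$, bounded by the Hofer norm. We use the following three facts.

\begin{itemize}
\item[(F1)] (Kislev--Shelukhin, \cite{KS}.) For every $H$ there is a number $b(H)$ with the following property. For any $F$ and any $\delta>\gamma(H)$, the barcodes of perturbations of $F$ and of $H*F$ are, after a relative shift by $b(H)$, within bottleneck distance $\delta$ in each degree. (The interleaving is the pair-of-pants product with representatives of the unit for $H$ and $\bar H$.)

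\item[(F2)] For every $F$ and $i\in\Z$, the actions of the capped orbits of index $i$ of a perturbation of $F$ are bounded. The bound depends only on $i$ and on the actions and mean indices of the capped orbits of $F$.

\item[(F3)] Let $\bar y$ be a non-degenerate capped orbit of $F$ with index $i$ and action $A$, and let $0<\sigma<\lambda_0$. Assume that, for some $J_t$, every non-trivial Floer cylinder asymptotic to $y$ at either end has energy greater than $\sigma$. Then every perturbation of $F$ which agrees with $F$ near $y$ has a bar of degree $i$ or $i-1$, with an endpoint at $A$ and of length at least $\sigma$.
\end{itemize}

To see (F2), note that by monotonicity the action minus a fixed multiple of the mean index is independent of the capping. It is therefore bounded on the compact set of periodic orbits of $F$. Both terms change little under a perturbation, and the index differs from the mean index by at most $n$.

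For (F3), compare \cite[Prop.\ 3.8]{CGG:ent}. The energy bound persists for regular data close to $(F,J)$. Otherwise we could translate the offending cylinders so that, counting from the end asymptotic to $y$, they first leave a small fixed neighborhood of $y$ at $s=0$. Since $\sigma<\lambda_0$, there is no bubbling, and a limit would contradict the hypothesis. Hence $\bar y$ spans a direct summand of the filtered complex in the window $(A-\sigma,A+\sigma)$. This summand comes from a bar with one endpoint at $A$ and the other outside the window.

\subsection{Non-resonance and integrability}
The eigenvalues off the unit circle can resonate with the unit ones. The next lemma shows that this is harmless.

\begin{Lemma}\label{lem:int}
Let $e\leq n/2$ be the number of distinct eigenvalues $\nu$ of $\Lambda$ with $|\nu|<1$ and $\operatorname{Im}\nu>0$. If $x$ has no resonances of order at most $2(e+1)K^{e+1}$, then $x$ is $K$-integrable.
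\end{Lemma}

\begin{proof}
There are no resonances of order one or two, so the unit eigenvalues are simple and non-real. Let $\nu_1,\dots,\nu_e$ be the eigenvalues in the statement, with arguments $2\pi\beta_1,\dots,2\pi\beta_e$.

The torus $T^m\times T^e$ acts on $T_xM$ as follows. The $j$-th circle of $T^m$ rotates the plane corresponding to $e^{\pm2\pi i\theta_j}$. An element $\tau$ of the $j$-th circle of $T^e$ acts by $e^{2\pi i\tau}$ on the generalized eigenspaces of $\nu_j$ and $1/\bar\nu_j$, and by $e^{-2\pi i\tau}$ on those of $\bar\nu_j$ and $1/\nu_j$. This action is real and symplectic, and it commutes with $\Lambda$.

Expand $G$ in complex coordinates diagonalizing $\Lambda_s$. Each monomial has a weight $(a,b)\in\Z^m\times\Z^e$ with $|a|+|b|\leq K$. Since the monomial is $\Lambda_s$-invariant,
\begin{equation}\label{eq:weights}
\langle a,\theta\rangle+\langle b,\beta\rangle\in\tfrac12\Z.
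\end{equation}
The factor $1/2$ accounts for negative real eigenvalues. Let $W$ be the real span of these weights. We claim that the projection $W\to\R^e$ is injective.

Choose a maximal family of weights $(a_i,b_i)$, $1\leq i\leq s\leq e$, with linearly independent $b_i$. If the claim fails, some weight $(a_0,b_0)$ lies outside their span. By Cramer's rule, $\sum_{i=0}^s n_ib_i=0$ for some integers with $n_0\neq0$ and $|n_i|\leq K^s$. Then $a=\sum n_ia_i$ is non-zero. By \eqref{eq:weights}, $2a$ is a resonance of order at most $2(s+1)K^{s+1}$, a contradiction.

Thus $a=-\Gamma b$ on $W$ for some linear map $\Gamma\colon\R^e\to\R^m$. The homomorphism $\xi\mapsto(\xi,\Gamma^{T}\xi)$ from $\R^m$ to the torus defines an action preserving $G$. Let $\mu_1,\dots,\mu_m$ be its quadratic Hamiltonians. On $E^c$ this is the standard action of $T^m$, and hence $G|_{E^c}$ is a polynomial in the $\mu_j|_{E^c}$. This polynomial has no constant or linear terms because $G=O(|w|^3)$.
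\end{proof}

\subsection{Recurrence on $\CP^n$}
Normalize the symplectic form on $\CP^n$ so that $\lambda_0=1$. For maps with exactly $n+1$ periodic points, the following estimate is essentially contained in \cite{GG:PR}.

\begin{Lemma}\label{lem:rec}
Let $\varphi\in\Ham(\CP^n)$ have finitely many periodic points. Then there is $l\geq1$ such that $\gamma(\varphi^{lk})\leq2k^{-1/n}$ for infinitely many $k$.
\end{Lemma}

\begin{proof}
Choose $l$ so that all periodic points are fixed by $g=\varphi^l$, and no eigenvalue of $Dg$ at these points is a root of unity other than $1$. Call a fixed point \emph{essential} if its local Floer homology is non-zero.

By Shelukhin's theorem, \cite{Sh}, the dimensions of the local Floer homology groups of $g$ add up to $n+1$. Hence $g$ has at most $n+1$ essential points. By our choice of $l$ and \cite{GG:gap}, local Floer homology is unchanged under iteration of $g$, up to a shift of degree. Thus all iterates $g^k$ have the same essential points. Denote their actions for a Hamiltonian generating $g$ by $A_i\in\R/\Z$.

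Action differences modulo $\Z$ do not depend on the generating Hamiltonian, and spectral invariants are actions of essential points. Therefore $\gamma(g^k)\equiv k(A_i-A_j)$ modulo $\Z$ for some $i$ and $j$. Furthermore,
\[
0\leq\gamma\leq n/(n+1)\quad\text{on }\Ham(\CP^n);
\]
see \cite{EP,KS}. By Dirichlet's theorem, for infinitely many $k$ all the numbers $k(A_i-A_0)$ lie within $k^{-1/n}$ of $\Z$. For large such $k$, the value $\gamma(g^k)$ is within $2k^{-1/n}$ of an integer, and this integer must be zero.
\end{proof}

\section{Crossing energy and the proofs of the main theorems}\label{sec:CE}

\subsection{Crossing energy for stable orbits}
Fix a Riemannian metric on $M$, with distance $d$. A \emph{chain} of length $L$ is a sequence $f_j\in\Ham(M)$, $j\in\Z/L$. The \emph{total error} of a sequence of points $v=(v_j)_{j\in\Z/L}$ is
\[
\eta(v)=\sum_j d\big(f_j(v_j),v_{j+1}\big).
\]
An \emph{orbit} of the chain is a sequence with zero total error.

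\begin{Definition}
Let $0<\rho\leq1\leq C$. An orbit $y$ is \emph{$(\rho,C)$-stable} if
\begin{itemize}
\item[(S1)] $\|Df_j\|\leq C$ on the ball $B(y_j,2\rho)$ for every $j$;
\item[(S2)] every sequence $v$ with $\max_j d(v_j,y_j)\leq\rho$ satisfies
\[
\max_j d(v_j,y_j)\leq C\eta(v).
\]
\end{itemize}
\end{Definition}

Let $F_j$ be any Hamiltonian on $[0,1]$ which generates $f_j$ and vanishes for $t\notin[1/4,3/4]$, and set $F=F_0*\dots*F_{L-1}$. Orbits of the chain correspond to $L$-periodic orbits of $F$.

\begin{Theorem}[Crossing energy]\label{thm:CE}
For every $C$ there is $c_0\in(0,\lambda_0)$, depending only on $C$, $(M,\omega)$ and the metric, with the following property. Let $y$ be a $(\rho,C)$-stable orbit of a chain of length $L$. Then $y$ is a non-degenerate orbit of $F$. Moreover, for a suitable $J_t$, every non-trivial Floer cylinder $u$ asymptotic to $y$ at either end satisfies
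\[
E(u)>\frac{c_0\,\rho^2}{\log 4L}.
\]
\end{Theorem}

It is essential for us that nothing is required of the maps $f_j$ outside the balls $B(y_j,2\rho)$, and that no bounds on the Hamiltonians $F_j$ enter.

\subsection{Proof of Theorem \ref{thm:B}}
We argue in four steps. Unless stated otherwise, constants depend only on $\varphi$, $K$ and the fixed choices made in Step 1. They are independent of $k$ and of the small scale $\rho>0$, which is chosen at the end.

\medskip\noindent\emph{Step 1: The model.}
Take $G$, $\mu$ and $N$ as in Definition \ref{def:int}. Write
\[
w=(z,p,q)\in E^c\oplus E^s\oplus E^u,\qquad \Lambda=R\oplus A\oplus B.
\]
Since $x$ is not elliptic, $E^u\neq0$. Choose a Euclidean norm for which the splitting is orthogonal, $R$ and the flows of the $\mu_i$ are isometries, and $\|A\|,\|B^{-1}\|\leq\lambda<1$. Such a norm is obtained by averaging adapted norms. We take a metric on $M$ equal to this one near $x$, and write $B(r)$ for the closed ball of radius $r$ centered at $x$.

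Set $\varphi_0=\Lambda\varphi_G$, and let $\tau$ be the time-one map of $N\circ\mu$. The flow of $N\circ\mu$ moves each point within its orbit under the flows of the $\mu_i$. Hence it preserves all balls $B(r)$. It also commutes with $\Lambda$ and with the flow of $G$. Cutting off $N\circ\mu$ outside a fixed small ball, we regard $\tau$ as an element of $\Ham(M)$. Near $x$, define
\[
f:=\tau^{-1}\varphi_0=\Lambda\circ\varphi_{G_1},\qquad G_1=G-N\circ\mu.
\]

The polynomials $G$ and $\mu_i$ are $\Lambda_s$-invariant, so their restrictions to $\{p=0\}$ and to $\{q=0\}$ depend only on $z$. Thus $G_1$ vanishes on both subspaces, i.e., each of its monomials contains a $p$-variable and a $q$-variable. The flow of $G_1$ therefore preserves both subspaces and keeps $z$ constant on them. Since $G_1=O(|w|^3)$, we conclude that
\begin{equation}\label{eq:f}
f(z,p,q)=\Big(Rz+O(|p||q|),\ Ap+O(|w||p|),\ Bq+O(|w||q|)\Big).
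\end{equation}

Next we make the normal form exact at scale $\rho$. The germ $g=\varphi^{-1}\varphi_0$ is $\id+O(|w|^K)$. The isotopy $g_s(w)=s^{-1}g(sw)$, $s\in[0,1]$, connects the identity to $g$ and is generated by a Hamiltonian of size $O(|w|^{K+1})$. Multiply this Hamiltonian by a cut-off function equal to one on $B(21\rho)$ and supported in $B(22\rho)$. Precomposing $\varphi$ with the resulting time-one map gives $\psi\in\Ham(M)$ with
\[
\psi=\varphi_0\ \text{ on } B(20\rho),\qquad \gamma(\varphi^{-1}\psi)\leq C_0\rho^{K+1}.
\]
Since $\gamma$ is a conjugation-invariant norm,
\begin{equation}\label{eq:psi}
\gamma(\varphi^k)\geq\gamma(\psi^k)-C_0k\rho^{K+1}.
\end{equation}

\medskip\noindent\emph{Step 2: The chain.}
Fix $\lambda_1\in(\lambda,1)$. By \eqref{eq:f}, $E^u$ is locally $f$-invariant, and $f^{-1}$ contracts it by the factor $\lambda_1$ near $x$. Pick $w_k\in E^u$ with $|w_k|=10\rho$ and set $w_j=f^{j-k}(w_k)$ for $0\leq j\leq k$. Then $|w_j|\leq10\rho\lambda_1^{k-j}$. We assume that $k$ is so large that $|w_0|\leq\rho/2$.

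Let $S=(-R^{-k})\oplus I\oplus I$. This is a symplectic isometry, and it stays in a compact set as $k$ varies. Fix a function $P$ equal to one on $B(3\rho)$ and supported in $B(4\rho)$. For a parameter $h>0$, define a chain of length $L=k+2$ as follows:
\begin{itemize}
\item $f_j=\tau^{-(j+1)}\psi\,\tau^{j}$ for $0\leq j<k$;
\item $f_k$ is any Hamiltonian diffeomorphism equal to $w\mapsto S(w-w_k)+w_0$ on $B(20\rho)$;
\item $f_{k+1}$ is the time-one map of $hP$.
\end{itemize}
For small $\rho$, the map $f_k$ is obtained by cutting off a path of affine symplectic maps.

As $\tau$ preserves balls and commutes with $\varphi_0$, we have $f_j=f$ on $B(20\rho)$ for $j<k$. Moreover, $f_{k+1}=\id$ on $B(3\rho)$. Hence
\[
y=(w_0,w_1,\dots,w_k,w_0)
\]
is an orbit of the chain. Finally,
\begin{equation}\label{eq:Theta}
f_k\circ\dots\circ f_0=\Theta\,\psi^k,\qquad\text{where }\Theta=f_k\,\tau^{-k}.
\end{equation}
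The map $\Theta$ sends $B(4\rho)$ to the ball of radius $4\rho$ centered at $w_0-w_k$. Since $|w_0-w_k|>9\rho$,
\begin{equation}\label{eq:disp}
\Theta\big(B(4\rho)\big)\cap B(4\rho)=\emptyset.
\end{equation}

\medskip\noindent\emph{Step 3: Stability.}
We claim that, for small $\rho$, the orbit $y$ is $(\rho,C)$-stable with $C$ independent of $k$, $\rho$ and $h$. Condition (S1) is clear. In verifying (S2), we let $C$ change from line to line.

Let $v_j=y_j+\xi_j$, where $\xi_j=(z_j,p_j,\delta_j)$ and $\Delta:=\max|\xi_j|\leq\rho$. Set $\epsilon_j=|v_{j+1}-f_j(v_j)|$ and $\eta=\sum\epsilon_j$. Since $y_j\in E^u$, the $z$- and $p$-components of $v_j$ are $z_j$ and $p_j$.

For the stable component, \eqref{eq:f} gives
\[
|p_{j+1}|\leq\lambda_1|p_j|+\epsilon_j\quad(j<k),\qquad
|p_{j+1}|\leq|p_j|+\epsilon_j\quad(j=k,k+1).
\]
Going once around the cycle, we get $|p_0|\leq\lambda_1^k|p_0|+\eta$, and so $|p_0|\leq\eta/(1-\lambda_1)$. Summing geometric series now yields
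\begin{equation}\label{eq:p}
\sum_j|p_j|\leq C\eta.
\end{equation}

For the center component, \eqref{eq:f} gives $|z_{j+1}-Rz_j|\leq|p_j|+\epsilon_j$ when $j<k$ and $\rho$ is small. Since $R$ is an isometry, \eqref{eq:p} implies that
\[
|z_j-R^jz_0|\leq C\eta\qquad(0\leq j\leq k).
\]
The last two maps of the chain give $|z_0+R^{-k}z_k|\leq\eta$. Hence $2|z_0|\leq C\eta$, and therefore $|z_j|\leq C\eta$ for all $j$.

For the unstable component, we use the fact that $f-\Lambda$ has Lipschitz constant $O(\rho)$ on $B(20\rho)$. Thus
\[
|\delta_j|\leq\lambda\big(|\delta_{j+1}|+C\rho\Delta+\epsilon_j\big)\quad(j<k),\qquad
|\delta_j|\leq|\delta_0|+\eta\quad(j=k,k+1).
\]
It follows that $(1-\lambda)\max|\delta_j|\leq C\rho\Delta+2\eta$.

Adding the three estimates, we obtain $\Delta\leq C\rho\Delta+C\eta$. For small $\rho$ this is (S2).

\medskip\noindent\emph{Step 4: Comparison of barcodes.}
Let $\sigma=c_0\rho^2/\log4L$, with $c_0$ given by Theorem \ref{thm:CE}. We claim that
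\begin{equation}\label{eq:claim}
\gamma(\psi^k)\geq\sigma/2.
\end{equation}
The argument is a variant of Ostrover's device of increasing a Hamiltonian on a displaced set, \cite{Os}.

Set $F'=F_0*\dots*F_k$ and $F^h=F'*hP$, where $hP$ is reparametrized in time so as to vanish outside $[1/4,3/4]$. The loop corresponding to $y$ and the linearized flow along it are independent of $h$. Fix a capping. The index $i$ of the capped orbit is then independent of $h$, and its action is $A_y+h$ for some $A_y\in\R$. By Step 3, Theorem \ref{thm:CE} and (F3), for every $h$ a perturbation of $F^h$ has a bar of degree $i$ or $i-1$, of length at least $\sigma$, with an endpoint at $A_y+h$.

Suppose that \eqref{eq:claim} fails. Then $\psi^{-k}=\varphi_H$ for some $H$ with $\gamma(H)<\sigma/2$. Apply (F1) with $\gamma(H)<\delta<\sigma/2$. The bar found above is longer than $2\delta$, so it is matched with a bar of a perturbation of $H*F^h$. This perturbation therefore has a capped orbit with index in $[i-1,i+1]$ and action at least
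\begin{equation}\label{eq:big}
A_y+h-|b(H)|-\sigma.
\end{equation}

On the other hand, by \eqref{eq:Theta}, the Hamiltonian $H*F^h$ generates $f_{k+1}\Theta$. By \eqref{eq:disp}, the fixed points of this map are exactly the fixed points of $\Theta$, and they lie outside the support of $P$. Hence the periodic orbits of $H*F^h$, their actions and their mean indices do not depend on $h$. By (F2), the actions in the index range $[i-1,i+1]$ are bounded independently of $h$. For large $h$, with $k$ and $\rho$ fixed, this contradicts \eqref{eq:big}. This proves \eqref{eq:claim}.

Combining \eqref{eq:psi} and \eqref{eq:claim}, we have
\[
\gamma(\varphi^k)\geq\frac{c_0\rho^2}{2\log4L}-C_0k\rho^{K+1}.
\]
Now choose $\rho$ so that
\[
\rho^{K-1}=\frac{c_0}{4C_0\,k\log4L}.
\]
This scale tends to zero as $k\to\infty$, and hence it is admissible for all large $k$. We obtain
\[
\gamma(\varphi^k)\geq\frac{c_0\rho^2}{4\log4L}
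\geq c\,k^{-2/(K-1)}(\log k)^{-1-2/(K-1)}.
\]
Since $K\geq3$, this implies the required inequality for large $k$. The finitely many remaining values of $k$ are handled by decreasing $c$: we have $\varphi^k\neq\id$ because $x$ is not elliptic, and so $\gamma(\varphi^k)>0$.\qed

\subsection{Proof of Theorem \ref{thm:A}}
Replacing $\varphi$ by an iterate, we may assume that the point $x$ is fixed; this does not change its return map. Let $K=2n+2$. Since $e\leq n/2$,
\[
2(e+1)K^{e+1}\leq(2n+2)^{n/2+2}.
\]
Hence $x$ is $K$-integrable by Lemma \ref{lem:int}. (When $e=0$, the left-hand side equals $4n+4$.)

If $\varphi$ had only finitely many periodic points, Theorem \ref{thm:B} and Lemma \ref{lem:rec} would give
\[
\frac{c}{(lk)^{2/(2n+1)}(\log lk)^2}\leq\gamma\big(\varphi^{lk}\big)\leq\frac{2}{k^{1/n}}
\]
for a fixed $l$ and infinitely many $k$. This is impossible, since $2/(2n+1)<1/n$.\qed

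\section{Proof of the crossing energy theorem}\label{sec:pfCE}

We first check that $y$ is non-degenerate. If $\xi\neq0$ were a periodic solution of the linearized chain, the sequence $v_j=\exp_{y_j}(\epsilon\xi_j)$ would have total error $O(\epsilon^2)$ and distance of order $\epsilon$ from $y$. This contradicts (S2). The energy bound is proved in three steps.

\medskip\noindent\emph{Step 1: The almost complex structure.}
Fix a compatible almost complex structure $J^0$ on $M$, independent of the chain. Let $\psi_j^t$, $t\in[0,1]$, be the flow of $F_j$.

The compatible complex structures on a symplectic vector space form a symmetric space of non-compact type. At each point of $M$, join $J^0$ to $f_j^*J^0$ by the unique geodesic $J'_{j,t}$, parametrized smoothly so as to be constant on $[0,1/4]$ and on $[3/4,1]$. Set
\[
J_{j+t}=(\psi_j^t)_*J'_{j,t}.
\]
Then $J_t=J^0$ and $F_t=0$ whenever $t$ is within $1/4$ of an integer. Since $Df_j$ is symplectic, (S1) also bounds its inverse. Hence, on $B(y_j,2\rho)$, the norms defined by $J'_{j,t}$ are equivalent to the fixed Riemannian norm, with a constant $C_1\geq 1$ depending only on $C$ and the fixed data.

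Consider a piecewise smooth loop $v\colon\R/L\Z\to M$ such that $d(v(j),y_j)\leq\rho$ for all $j$, and set
\[
\ell(v)=\int_0^L\big|\dot v-X_F(v)\big|_t\,dt.
\]
We claim that the sequence $(v(j))_j$ satisfies
\begin{equation}\label{eq:ell}
\eta\leq CC_1\,\ell(v),\quad\text{provided that }C_1\ell(v)<\rho.
\end{equation}

Indeed, let $\ell_j$ be the part of the integral over $[j,j+1]$. The path $t\mapsto(\psi_j^t)^{-1}v(j+t)$ runs from $v(j)$ to $f_j^{-1}v(j+1)$, and its length with respect to the norms of $J'_{j,t}$ is $\ell_j$. Thus it cannot leave $B(y_j,2\rho)$, and its Riemannian length is at most $C_1\ell_j$. By (S1), its image under $f_j$ has length at most $CC_1\ell_j$. This image connects $f_j(v(j))$ to $v(j+1)$. Summing over $j$ proves \eqref{eq:ell}.

\medskip\noindent\emph{Step 2: The first exit.}
By the mean value inequality, \cite[Lemma 4.3.1]{MS}, there are constants $\hbar>0$ and $c_1>0$ such that a $J^0$-holomorphic disk of radius $1/8$ and energy at most $E\leq\hbar$ satisfies $|\partial_su|\leq c_1\sqrt E$ at its center. Take $c_0<\min\{\hbar,\lambda_0\}$, to be decreased below.

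Suppose that $u$ is a non-trivial Floer cylinder asymptotic to $y$ with
\[
E:=E(u)\leq\frac{c_0\rho^2}{\log4L}.
\]
We assume that $u$ is asymptotic to $y$ at $-\infty$; the other case is symmetric.

The function $D(s)=\max_jd(u(s,j),y_j)$ tends to zero as $s\to-\infty$. We claim that it attains the value $\rho$. If not, then along a sequence $s_i\to+\infty$ the loops $u(s_i,\cdot)$ converge to a periodic orbit $y'$ with $\max_jd(y'_j,y_j)\leq\rho$. By (S2), $y'=y$. Then $E$ is the difference of the actions of two cappings of $y$, and so $E\in\lambda_0\Z$. This is impossible because $0<E<\lambda_0$.

After translating $s$ and relabeling the chain cyclically, we may therefore assume that
\begin{equation}\label{eq:exit}
D(s)\leq\rho\ \text{ for all } s\leq0,\qquad d\big(u(0,0),y_0\big)=\rho.
\end{equation}

\medskip\noindent\emph{Step 3: Slanted loops.}
For $a\in[0,1]$, consider the loop
\[
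v_a(t)=u\big(-a|t|,\,t\big),\qquad t\in[-L/2,L/2].
\]
It is closed and piecewise smooth, and $\max_jd(v_a(j),y_j)=\rho$ by \eqref{eq:exit}. The Floer equation gives $|\partial_tu-X_F|_t=|\partial_su|_t$, and hence $|\dot v_a-X_F|_t\leq2|\partial_su|_t$.

We now average over $a$. For $|t|\leq1/8$, the map $u$ is $J^0$-holomorphic on the disk of radius $1/8$ centered at $(s,t)$. Hence $|\partial_su|\leq c_1\sqrt E$ at such points. For $|t|\geq1/8$, we substitute $s=-a|t|$ and apply the Cauchy--Schwarz inequality on the region
\[
\Omega=\big\{(s,t)\ :\ 1/8\leq|t|\leq L/2,\ -|t|\leq s\leq0\big\}.
\]
This gives
\begin{align*}
\int_0^1\ell(v_a)\,da
&\leq\frac{c_1}{2}\sqrt E+2\iint_\Omega\frac{|\partial_su|_t}{|t|}\,ds\,dt\\
&\leq\frac{c_1}{2}\sqrt E+2\sqrt E\left(\iint_\Omega\frac{ds\,dt}{t^2}\right)^{1/2}\\
&=\frac{c_1}{2}\sqrt E+2\sqrt{2E\log4L}.
\end{align*}
Thus, with $c_2=c_1/2+2\sqrt2$, there is $a\in[0,1]$ such that
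\[
\ell(v_a)\leq c_2\sqrt{E\log4L}\leq c_2\sqrt{c_0}\,\rho.
\]

Decrease $c_0$ so that $C^2C_1c_2\sqrt{c_0}\leq1/2$. Then \eqref{eq:ell} applies to $v_a$, and (S2) yields
\[
\rho=\max_jd\big(v_a(j),y_j\big)\leq C^2C_1\,\ell(v_a)\leq\rho/2.
\]
This contradiction proves Theorem \ref{thm:CE}.\qed

\end{document}
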